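\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dd}{\mathcal D}
\newcommand{\one}{\mathds 1}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}}

\title{Sharp conditions for the null-controllability of the\\ fractional heat equation and related equations}
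\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation $(\partial_t+\rho(\sqrt{-\Delta}))f=\one_Qu$ on a Riemannian manifold of any dimension, for regularly varying holomorphic symbols such as $\rho(\xi)=\xi^\alpha\log^p(2+\xi)$. On a compact manifold, with or without boundary, and for a fixed control region that has positive measure and is not dense, we prove that null-controllability holds if and only if $\int^\infty\mathrm d\xi/\rho(\xi)<\infty$. The same integral gives two-sided bounds on the cost. The negative part holds on every manifold and every domain. In particular, the spectral fractional heat equation is never null-controllable from such a region if $\alpha\le1$. The case $\alpha=1$ was conjectured by Koenig.

For moving control regions we find the geometric control condition, which is necessary and sufficient up to taking closures. The region must visit every point if $\alpha<1$, and it must separate the initial time from the final time if $\alpha=1$. For general symbols, the passage from the first regime to the next is governed by a second integral, $\int^\infty\rho(\xi)\xi^{-2}\dd\xi$.
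\end{abstract}

\section{Introduction}
\subsection{The null-controllability problem}
Let $M$ be a connected smooth Riemannian manifold of dimension $d\ge1$. It need not be compact or complete, so any connected open subset of $\R^d$ is allowed. Let $A$ be any nonnegative self-adjoint extension of $-\Delta|_{C_c^\infty(M)}$. We set $\Lambda=\sqrt A$ and write $E(J)$ for the spectral projectors of $\Lambda$. Unmarked norms and scalar products are those of $L^2$.

We speak of the \emph{compact case} when $M$ is the interior of a compact smooth Riemannian manifold $\overline M$, with Dirichlet conditions if the boundary is not empty.

Given a symbol $\rho$ and a measurable set $Q\subset(0,T)\times M$, we consider
\begin{equation}\label{eq:main}
(\partial_t+\rho(\Lambda))f=\one_Qu,\qquad f(0)=f_0\in L^2(M),
\end{equation}
whose solution is defined by Duhamel's formula. The \emph{fractional heat equation} corresponds to $\rho(\xi)=\xi^\alpha$, and the \emph{half-heat equation} to $\rho(\xi)=\xi$.

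\begin{definition}
Equation~\eqref{eq:main} is \emph{null-controllable on $Q$} if for every $f_0\in L^2(M)$ some $u\in L^2(Q)$ gives $f(T)=0$. When $Q=(0,T)\times\omega$, we say that it is null-controllable \emph{on $\omega$ in time $T$}. The \emph{cost} $C_T$ is then the least constant such that $u$ can always be chosen with $\|u\|\le C_T\|f_0\|$.
\end{definition}

We want to know how much dissipation null-controllability requires, and which geometric condition replaces dissipation when there is too little of it. Powers of $\xi$ are too coarse a scale for this, so we use the following class.

\begin{definition}\label{def:regular}
A locally bounded Borel function $\rho\colon[0,\infty)\to[0,\infty)$ is a \emph{regular symbol of order $\alpha>0$} if, for some $K>0$, its restriction to $(K,\infty)$ extends to a holomorphic function without zeros on $\Cc=\{|\xi|>K,\ \lvert\arg\xi\rvert<\pi\}$, and
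\[
\xi\rho'(\xi)/\rho(\xi)\to\alpha\qquad\text{uniformly as }|\xi|\to\infty\text{ in }\Cc.
\]
\end{definition}

Examples are $\xi^\alpha$ and $(1+\xi^2)^{\alpha/2}$, possibly multiplied by real powers of $\log(2+\xi)$ and of iterated logarithms.

\subsection{Statement of the results}
We begin with fixed control regions.

\begin{theorem}\label{th:power}
Let $M$ be arbitrary, let $0<\alpha\le1$, and let $\omega\subset M$ be measurable, nonempty and not dense. The fractional heat equation is not null-controllable on $\omega$ in any time. More precisely, no nonzero $f_0$ whose support is compact and disjoint from $\overline\omega$ can be steered to $0$.
\end{theorem}

Koenig~\cite{Koenig20} proved the lack of null-controllability for $\alpha<1$ on $\R^d\times\T^{d'}$. He left open the case of domains and conjectured the result for $\alpha=1$. Theorem~\ref{th:power} is a special case of the following criterion. For $N>K$, set
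\[
I(N)=\int_N^\infty\frac{\mathrm d\xi}{\rho(\xi)}\in(0,\infty].
\]

\begin{theorem}\label{th:criterion}
Let $\rho$ be a regular symbol, and let $\omega\subset M$ be measurable, nonempty and not dense.
\begin{enumerate}
\item If $\int^\infty\mathrm d\xi/\rho(\xi)=\infty$, the conclusions of Theorem~\ref{th:power} hold for~\eqref{eq:main}, on every $M$.
\item Suppose that $\int^\infty\mathrm d\xi/\rho(\xi)<\infty$, that we are in the compact case, and that $\omega$ has positive measure. Then~\eqref{eq:main} is null-controllable on $\omega$ in every time. If $\mathcal N$ denotes the inverse function of $I$, there is $C>0$ such that, for small $T$,
\begin{equation}\label{eq:cost}
C^{-1}\mathcal N(CT)\le\log C_T\le C\,\mathcal N(T/C).
\end{equation}
\end{enumerate}
\end{theorem}

The null-controllability in part~2 and the upper bound in~\eqref{eq:cost} come from the usual Lebeau--Robbiano iteration. What is new is that this iteration is optimal in every geometry: when its time steps cannot be summed, the equation is not null-controllable. The criterion depends neither on the dimension nor on $\omega$.

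For example, $\rho(\xi)=\xi\log^p(2+\xi)$ gives null-controllability if and only if $p>1$, and then $\log\log C_T\asymp T^{-1/(p-1)}$. So it is not enough that $\rho(\xi)/\xi\to\infty$, that is, that the dissipation dominates the exponent of the spectral inequality.

We now let the control region move. In the compact case, a \emph{vertical segment} is a set $[0,T]\times\{x\}$ with $x\in\overline M$. A \emph{crossing} is a connected subset of $[0,T]\times\overline M$ that meets both $\{t=0\}$ and $\{t=T\}$.

\begin{theorem}\label{th:moving}
In the compact case, let $Q$ be a nonempty open subset of $(0,T)\times\overline M$, and let $\rho(\xi)=\xi^\alpha$.
\begin{enumerate}
\item If $0<\alpha<1$, then~\eqref{eq:main} is null-controllable on $Q$ if $Q$ meets every vertical segment. It is not if $\overline Q$ misses one of them.
\item If $\alpha=1$, then~\eqref{eq:main} is null-controllable on $Q$ if $Q$ meets every crossing. It is not if $\overline Q$ misses one of them.
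\item If $\alpha>1$, then~\eqref{eq:main} is null-controllable on $Q$.
\end{enumerate}
\end{theorem}

Part~3 is known and is included for comparison. The most demanding condition is the one for $\alpha=1$, so more dissipation can destroy null-controllability. This already shows for a fixed region if we add a drift.

\begin{corollary}\label{cor:drift}
Let $c\in\R^d$, let $\omega\subset\T^d$ be open, nonempty and not dense, and consider
\[
(\partial_t+c\cdot\nabla+(-\Delta)^{\alpha/2})f=\one_\omega u .
\]
Suppose that every segment $\{x+tc:0<t<T\}$ meets $\omega$. Then this equation is null-controllable in time $T$ for every $\alpha>0$ except $\alpha=1$. For $\alpha=1$ it is not null-controllable in any time.
\end{corollary}

On $\T=\R/2\pi\mathbb Z$, with $c\ne0$ and $\omega$ an arc of length $\ell<2\pi$, Theorem~\ref{th:moving} gives the minimal time. It is $(2\pi-\ell)/|c|$ for $\alpha<1$, infinite for $\alpha=1$, and $0$ for $\alpha>1$.

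The last theorem locates the end of the first regime exactly.

\begin{theorem}\label{th:second}
In the compact case, let $\rho$ be a regular symbol with $\int^\infty\mathrm d\xi/\rho(\xi)=\infty$.
\begin{enumerate}
\item If $\int^\infty\rho(\xi)\xi^{-2}\dd\xi<\infty$, both conclusions of part~1 of Theorem~\ref{th:moving} hold.
\item If $\int^\infty\rho(\xi)\xi^{-2}\dd\xi=\infty$, then~\eqref{eq:main} is not null-controllable on any $Q\subset\bigcup_{j=1}^n[a_j,b_j]\times\omega_j$, where the intervals $[a_j,b_j]\subset[0,T]$ are disjoint and no $\omega_j$ is dense. This holds even if the $\omega_j$ cover $\overline M$.
\end{enumerate}
\end{theorem}

Thus the symbols $\xi\log^p(2+\xi)$ fall into three classes: $p<-1$, $-1\le p\le1$, and $p>1$.

\begin{remark}
\begin{enumerate}
\item Some regularity of $\rho$ is needed. On $\T$ with $\rho(\xi)=\sin^2(\pi\xi/2)$, the free solutions are $g_1(x)+e^{-t}g_2(x)$ with $g_1$ $\pi$-periodic and $g_2$ $\pi$-antiperiodic. They are observable from $(0,\pi)$.
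\item We do not decide the borderline cases of Theorem~\ref{th:moving}, in which $\overline Q$ satisfies the geometric condition and $Q$ does not. When both integrals diverge, we treat general regions $Q$ only for $\rho(\xi)=\xi$.
\end{enumerate}
\end{remark}

\subsection{Bibliographical comments}
\subsubsection{Strong dissipation and the spectral inequality}
In the compact case, for every $\omega$ of positive measure there is $\kappa>0$ such that
\begin{equation}\label{eq:spectral}
\|g\|\le\kappa e^{\kappa N}\|g\|_{L^2(\omega)}\qquad\text{for all }N\ge0\text{ and }g=E([0,N])g .
\end{equation}
See~\cite{LR,JL} for open sets and~\cite{BM} for measurable sets. By the method of Lebeau and Robbiano~\cite{LR}, this gives null-controllability for $\alpha>1$~\cite{MZ,Miller06}, with $\log C_T\le CT^{-1/(\alpha-1)}$~\cite{Miller10}. Duyckaerts and Miller~\cite{DM} extended the method to symbols that exceed $\xi$ only by suitable logarithmic factors. The suggestion that the method is in some sense optimal is made in~\cite{Koenig20}.

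\subsubsection{Weak dissipation}
For scalar controls in dimension one, the moment method~\cite{FR} and M\"untz's theorem lead to the condition $\sum_n1/\rho(n)<\infty$; see~\cite{MZ,Miller06,DM}. These arguments count zeros of a scalar function and do not apply to controls in $L^2(Q)$. Theorem~\ref{th:criterion} shows that this one-dimensional condition is nevertheless the right one for internal controls in all dimensions.

To our knowledge, the earlier negative results for~\eqref{eq:main} with internal controls all concern flat spaces without boundary. The case $\alpha<1$ is treated in~\cite{Koenig20} with coherent states. The half-heat equation is treated on the circle in~\cite{Koenig17} with Runge's theorem, and on the line in~\cite{Lissy} with prolate spheroidal wave functions. Hartmann and Koenig~\cite{HK} study its null-controllable states on the circle. Alphonse and Koenig~\cite{AK} obtain null-controllability on $\R^d$ for $\alpha\le1$ from certain dense sets which do not have full measure. So ``not dense'' cannot be replaced by ``not of full measure'' in Theorem~\ref{th:power}.

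\subsubsection{Moving control regions}
Moving regions are known to restore null-controllability for equations with a bounded branch of spectrum~\cite{MRR,CRZ}. For the fractional heat equation on $\R^d$ with $\alpha\ge1$, Alphonse and Martin~\cite{AM} characterize the moving regions that give approximate null-controllability with uniform cost, which is a weaker property. We know of no earlier geometric characterization of exact null-controllability from moving regions for $\alpha\le1$.

\subsection{Outline of the proof, structure of the article}
For the negative results we do not build counterexamples to an observability inequality. We assume that a control exists, and attach to it a holomorphic function that decays too fast to be nonzero. Section~\ref{sec:informal} explains the idea, and Section~\ref{sec:tools} collects the tools. Fixed regions are treated in Section~\ref{sec:fixed} and moving regions in Section~\ref{sec:moving}. Appendix~\ref{sec:other} deals with other equations.

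Several ingredients are borrowed. The use of the wave equation to localize functions of $\Lambda$ goes back to Cheeger, Gromov and Taylor~\cite{CGT}. The compactness--uniqueness argument of Section~\ref{sec:sweep} follows the scheme of Bardos, Lebeau and Rauch~\cite{BLR}. In Section~\ref{sec:half}, the cutoff argument is close to that of Duprez and Koenig~\cite{DK} for the Grushin equation, and the unique continuation argument is a dual form of the Runge argument of~\cite{Koenig17}.

\section{Informal presentation of the proof}\label{sec:informal}
Suppose that $u$ steers $f_0$ to $0$ from $\omega$, and let
\begin{equation}\label{eq:H}
H(z)=e^{-Tz}f_0+\int_0^Te^{-(T-t)z}\one_\omega u(t)\dd t .
\end{equation}
The equality $f(T)=0$ says that $H(\rho(\lambda))$ is orthogonal to the eigenfunctions of $\Lambda$ with eigenvalue $\lambda$. Hence
\[
F(\xi)=(A-\xi^2)^{-1}H(\rho(\xi))
\]
has no poles on the positive axis, and it is bounded where $\Re\rho(\xi)\ge0$.

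The point is that this formula involves only the resolvent of the \emph{local} operator $A$. Away from $\omega$ and $\supp f_0$, the function $F(\xi)$ solves the Helmholtz equation, so it has size $e^{-\delta\lvert\Im\xi\rvert}$ there.

Take $z=\rho(\xi)$ as the variable. We get a bounded holomorphic function on a half-plane, whose boundary values have size $\exp(-c\rho^{-1}(|z|))$. Such a function vanishes if $\int^\infty\rho^{-1}(y)y^{-2}\dd y=\infty$, and this is the condition $\int^\infty\mathrm d\xi/\rho=\infty$. Then $F$ vanishes on a shell around $\supp f_0$. Cutting $F$ off along this shell, we find that $f_0$ is in the range of $A-\xi^2$ for all large real $\xi$, which forces $f_0=0$.

The second integral appears when the same uniqueness theorem is applied in the upper half-plane of the variable $\xi$.

\section{Some technical tools}\label{sec:tools}
\subsection{Regular symbols}
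\begin{lemma}\label{lem:symbol}
Let $\rho$ be a regular symbol of order $\alpha$.
\begin{enumerate}
\item We have $\rho(re^{i\theta})=\rho(r)e^{i\theta(\alpha+o(1))}$ as $r\to\infty$, uniformly in $|\theta|<\pi$. For each $\epsilon>0$, the function $r^{-\alpha+\epsilon}\rho(r)$ is eventually increasing and $r^{-\alpha-\epsilon}\rho(r)$ is eventually decreasing.
\item Let $\alpha\ge1$ and let $K_1$ be large. Near $\{\Re z\ge K_1\}$ there is a holomorphic function $\sigma$, with values in $\Cc\cap\{\lvert\arg\xi\rvert\le3\pi/4\}$ and positive on the real axis, such that $\rho(\sigma(z))=z$ and $z\sigma'(z)/\sigma(z)\to1/\alpha$. Moreover
\begin{gather}
\lvert\Im\sigma(z)\rvert\ge c\,\sigma(|z|)\ge1\qquad\text{if }\lvert\arg z\rvert\ge\pi/4,\label{eq:imsigma}\\
\int_{\rho(N)}^\infty\frac{\sigma(y)}{y^2}\dd y=\frac N{\rho(N)}+I(N)\qquad\text{for large }N.\label{eq:fubini}
\end{gather}
\item If $\alpha=1$, then $\sigma(\rho(\xi))=\xi$ for all large $\xi\in\Cc$ with $\Re\rho(\xi)\ge K_1$.
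\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell(w)=\log\rho(e^w)$ on the half-strip $S=\{\Re w>w_0,\ \lvert\Im w\rvert<\pi\}$, with $\ell$ real on the real axis. Then $\ell'\to\alpha$, which gives part~1.

Choose $w_0$ so that $|\ell'-\alpha|<1/10$ on $S$. As $S$ is convex, $\ell$ is injective. Let $\Re\zeta$ be large and $\lvert\Im\zeta\rvert<2$, and let $w_1$ be the real solution of $\ell(w_1)=\Re\zeta$. The map $w\mapsto w-(\ell(w)-\zeta)/\alpha$ is a contraction of the disc $|w-w_1|\le3$. So $\ell^{-1}(\zeta)$ exists, and $(\ell^{-1})'\to1/\alpha$.

Set $\sigma(z)=\exp\ell^{-1}(\log z)$. Then $\sigma(re^{i\theta})=\sigma(r)e^{i\theta(1/\alpha+o(1))}$, which gives the bound on the argument and~\eqref{eq:imsigma}. Formula~\eqref{eq:fubini} follows from Fubini's theorem.

In part~3 we have $\lvert\Im\ell(\log\xi)\rvert<3\pi/2$. So $\Re\rho(\xi)>0$ forces $\ell(\log\xi)$ to be the principal logarithm of $\rho(\xi)$, and injectivity concludes.
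\end{proof}

\subsection{Decay of the resolvent}
\begin{lemma}\label{lem:resolvent}
Let $h,v\in L^2(M)$. Suppose that the closed $\delta$-neighborhood of $\supp h$ is compact and that $v$ vanishes on it. Then, for $\lvert\Im\xi\rvert\ge1$,
\[
|\langle(A-\xi^2)^{-1}v,h\rangle|\le e^{-\delta\lvert\Im\xi\rvert}\|v\|\,\|h\| .
\]
\end{lemma}

\begin{proof}
First let $h$ be smooth. For $|s|<\delta$, the wave equation with data $(h,0)$ has a smooth solution supported within distance $|s|$ of $\supp h$. This solution takes values in $C_c^\infty(M)\subset D(A)$, so it equals $\cos(s\Lambda)h$, whatever the extension $A$ is. The support property extends to $h\in L^2$ by approximation.

Hence $\langle v,\cos(s\Lambda)h\rangle=0$ for $|s|<\delta$. We may assume $\Im\xi>0$, and we conclude with
\[
(A-\xi^2)^{-1}=\frac i\xi\int_0^\infty e^{i\xi s}\cos(s\Lambda)\dd s.\qedhere
\]
\end{proof}

\subsection{Uniqueness theorems and multipliers}
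We use four classical facts. The first two can be found in~\cite[Ch.~III and~IV]{Koosis}.

\step{Poisson's inequality.} Let $\Phi$ be holomorphic near $\{\Re z\ge a\}$ with $|\Phi|\le1$ on this half-plane. For real $x>a$,
\begin{equation}\label{eq:poisson}
\log|\Phi(x)|\le\frac1\pi\int_\R\frac{(x-a)\log|\Phi(a+iy)|}{(x-a)^2+y^2}\dd y .
\end{equation}
In particular, $\Phi=0$ if $\int_\R\log|\Phi(a+iy)|(1+y^2)^{-1}\dd y=-\infty$.

\step{The Denjoy--Carleman theorem.} Let $M_k>0$ satisfy $\int^\infty\log(\sup_kr^k/M_k)\,r^{-2}\dd r=\infty$. If a smooth function on an interval satisfies $|W^{(k)}|\le C^{k+1}M_k$ for all $k$ and vanishes on a subinterval, then it is zero.

\step{Unique continuation}~\cite{Aronszajn}. A harmonic function on a connected Riemannian manifold that vanishes on a nonempty open set is zero. We apply this on open subsets of $\R\times M$.

\step{Ingham's multiplier}~\cite{Ingham}. Let $\varpi\ge0$ be nondecreasing with $\int^\infty\varpi(r)r^{-2}\dd r<\infty$, and let $a>0$. There is an even entire function $\zeta$ with
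\begin{equation}\label{eq:ingham}
\zeta(0)=1,\qquad|\zeta(s)|\le Ce^{a\lvert\Im s\rvert-\varpi(|s|)}\quad(s\in\C).
\end{equation}
Indeed, the numbers $a_j=e/\inf\{r:\varpi(r)\ge j\}$, defined for large $j$, are summable. One can take $\zeta(s)=\prod_{j\ge j_0}\sin(a_js)/(a_js)$ with $j_0$ large.

\section{Fixed control regions}\label{sec:fixed}
In this section $Q=(0,T)\times\omega$, with $\omega$ nonempty.

\subsection{The holomorphic function attached to a control}
In view of the appendix, we allow complex symbols.

\begin{hypothesis}\label{hyp}
The function $\rho\colon[0,\infty)\to\C$ is Borel, $\Re\rho\ge0$, and one of the following holds.
\begin{itemize}
\item[(R)] On $(K,\infty)$, $\rho$ is as in Definition~\ref{def:regular}, with $\alpha\ge1$. We then set $\Dd=\Cc$.
\item[(W)] The restriction of $\rho$ to $(K,\infty)$ extends holomorphically to $\Dd=\{\Re\xi>K,\ \lvert\Im\xi\rvert<K^{-1}\Re\xi\}$, with $\rho(\xi)=o(|\xi|)$ there.
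\end{itemize}
\end{hypothesis}

Regular symbols of order $\alpha<1$ satisfy (W). We call a state \emph{low-frequency} if it belongs to the range of $E([0,K])$. Let $H$ be given by~\eqref{eq:H}, and set $m=\|f_0\|+\sqrt T\|u\|$. Then $\|f(T)\|\le m$, and $\|H(z)\|\le m$ for $\Re z\ge0$.

\begin{lemma}\label{lem:F}
Assume Hypothesis~\ref{hyp} and suppose that $f(T)$ is low-frequency. The function $F(\xi)=(A-\xi^2)^{-1}H(\rho(\xi))$ extends from $\Dd\setminus\R$ to a holomorphic function $\Dd\to L^2(M)$, with
\begin{equation}\label{eq:F}
F(\xi)\in D(A),\qquad(A-\xi^2)F(\xi)=H(\rho(\xi)).
\end{equation}
Under \textup{(R)}, we have $\|F(\sigma(z))\|\le m$ for $\Re z\ge K_1$, where $K_1$ depends only on $\rho$. Under \textup{(W)}, there is $\epsilon>0$ such that $\|F(\xi)\|\le e^{o(N)}$ for $|\xi-N|\le\epsilon N$, as $N\to+\infty$.
\end{lemma}

\begin{proof}
For $0\le s\le T$ and $r\ge0$, let
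\[
q_{s,\xi}(r)=\frac{e^{-s\rho(\xi)}-e^{-s\rho(r)}}{r^2-\xi^2}.
\]
Subtracting Duhamel's formula for $f(T)$ from~\eqref{eq:H}, we get, for nonreal $\xi$,
\begin{equation}\label{eq:division}
F(\xi)=q_{T,\xi}(\Lambda)f_0+\int_0^Tq_{T-t,\xi}(\Lambda)\one_\omega u(t)\dd t+(A-\xi^2)^{-1}f(T).
\end{equation}
The singularity of $q_{s,\xi}(r)$ at $\xi=r$ is removable. So $q_{s,\xi}(r)$ is holomorphic in $\xi\in\Dd$, and it is bounded in $(s,r)$, locally uniformly in $\xi$. The last term of~\eqref{eq:division} is holomorphic for $|\xi|>K$, with norm at most $m/(|\xi|^2-K^2)$. This gives the extension, and~\eqref{eq:F} follows because $A$ is closed.

Assume (R) and let $\xi=\sigma(z)$. Then $|\xi|$ is large, $\Re\rho(\xi)\ge0$ and $|r+\xi|\ge|\xi|/2$. We claim that
\[
|e^{-s\rho(\xi)}-e^{-s\rho(r)}|\le2|r-\xi|.
\]
This is clear if $|r-\xi|\ge1$. Otherwise $r$ is large, so $\Re\rho\ge0$ on the disc of center $r$ and radius $1$, and Schwarz's lemma applies. Thus $|q_{s,\xi}|\le4/|\xi|$, and the bound follows for $K_1$ large.

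Under (W), choose $\epsilon$ so that the disc $|\xi-N|\le2\epsilon N$ lies in $\Dd$ for large $N$. On this disc $|e^{-s\rho}|\le e^{o(N)}$, and the same argument applies.
\end{proof}

The next estimate is the main step.

\begin{proposition}\label{prop:small}
In the setting of Lemma~\ref{lem:F}, let $O$ be an open set whose closed $\delta$-neighborhood is compact and disjoint from $\omega\cup\supp f_0$. There is $c_0>0$ such that, for large real $N$,
\[
\|F(N)\|_{L^2(O)}\le
\begin{cases}
m\,e^{-c_0\rho(N)I(N)}&\text{under \textup{(R)}},\\
e^{-c_0N}&\text{under \textup{(W)}},
\end{cases}
\]
with the convention $e^{-\infty}=0$. Under \textup{(R)}, $c_0$ and the threshold on $N$ depend only on $\rho$ and $\delta$.
\end{proposition}

\begin{proof}
Let $h\in L^2(O)$ with $\|h\|=1$, and set $\Phi(\xi)=\langle F(\xi),h\rangle$. We may assume $m>0$.

Assume (R). The function $\Phi(\sigma(z))/m$ is bounded by $1$ on $\{\Re z\ge K_1\}$. By Lemma~\ref{lem:resolvent} and~\eqref{eq:imsigma},
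\[
|\Phi(\sigma(K_1+iy))|\le m\,e^{-c\delta\sigma(|y|)}\qquad(|y|\ge K_1).
\]
We apply~\eqref{eq:poisson} at $x=\rho(N)\ge2K_1$ and keep only the part $y\ge x$ of the integral. With~\eqref{eq:fubini}, this gives
\[
\log\frac{|\Phi(N)|}m\le-\frac{c\delta}{4\pi}\,x\int_x^\infty\frac{\sigma(y)}{y^2}\dd y\le-\frac{c\delta}{4\pi}\,\rho(N)I(N).
\]

Assume (W). Lemmas~\ref{lem:resolvent} and~\ref{lem:F} give $|\Phi(\xi)|\le e^{o(N)-\delta\lvert\Im\xi\rvert}$ on the circle $|\xi-N|=\epsilon N$. Since $\log|\Phi|$ is subharmonic, $\log|\Phi(N)|\le o(N)-2\delta\epsilon N/\pi$.

Both bounds are uniform in $h$, which proves the proposition.
\end{proof}

We use it as follows. Suppose that $f_0$ is supported in a compact set $B\subset M\setminus\overline\omega$. Choose $\chi\in C_c^\infty(M\setminus\overline\omega)$ equal to $1$ near $B$, and let $O$ be a small neighborhood of $\supp\nabla\chi$. By elliptic regularity, $\chi F(N)$ is a compactly supported $H^2$ function, so it belongs to $D(A)$. From~\eqref{eq:F} we get
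\begin{equation}\label{eq:cut}
(A-N^2)(\chi F(N))=e^{-T\rho(N)}f_0-[\Delta,\chi]F(N).
\end{equation}
On $O$ we have $(\Delta+N^2)F(N)=0$, so Caccioppoli's inequality gives
\begin{equation}\label{eq:cacc}
\|[\Delta,\chi]F(N)\|\le CN\|F(N)\|_{L^2(O)}.
\end{equation}

\subsection{Lack of null-controllability}
The following proposition contains Theorem~\ref{th:power} and part~1 of Theorem~\ref{th:criterion}.

\begin{proposition}\label{prop:lack}
Assume Hypothesis~\ref{hyp}, with $\int^\infty\mathrm d\xi/\rho=\infty$ in case \textup{(R)}. If the support of $f_0$ is compact and disjoint from $\overline\omega$, and if $f(T)$ is low-frequency, then $f_0=0$.
\end{proposition}

\begin{proof}
\step{Step 1: the spectral measure of $f_0$ decays exponentially.} For large real $\xi$, set
\[
G(\xi)=e^{T\rho(\xi)}\chi F(\xi),\qquad R(\xi)=e^{T\rho(\xi)}[\Delta,\chi]F(\xi).
\]
By~\eqref{eq:cut}, $f_0=(A-\xi^2)G(\xi)+R(\xi)$. Hence, for every integer $n\ge1$,
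\[
\big\|E\big([\xi,\xi+\tfrac1n)\big)f_0\big\|\le\frac{2\xi+1}n\|G(\xi)\|+\|R(\xi)\|.
\]
We cut $[N,N+1)$ into $n$ such intervals and add the squares:
\begin{equation}\label{eq:windows}
\|E([N,N+1))f_0\|^2\le\frac{CN^2}n\sup_{[N,N+1]}\|G\|^2+2n\sup_{[N,N+1]}\|R\|^2 .
\end{equation}

In case (R), Proposition~\ref{prop:small} and~\eqref{eq:cacc} give $R=0$. Letting $n\to\infty$ shows that the left-hand side of~\eqref{eq:windows} is zero for large $N$.

In case (W), we have $\|G\|\le e^{o(N)}$ and $\|R\|\le e^{-c_0N+o(N)}$ on $[N,N+1]$. The choice $n=\lceil e^{c_0N}\rceil$ bounds the left-hand side by $e^{-c_0N+o(N)}$.

In both cases, $f_0\in D(e^{s_0\Lambda})$ for some $s_0>0$.

\step{Step 2: conclusion.} The function
\[
v(s)=\cosh(s\Lambda)f_0=\sum_{k\ge0}\frac{s^{2k}}{(2k)!}A^kf_0
\]
is harmonic on $(-s_0,s_0)\times M$. Each term of the series vanishes on $M\setminus\supp f_0$, which is open and contains $\omega$. By unique continuation $v=0$, so $f_0=0$.
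\end{proof}

\subsection{Null-controllability and its cost}
\begin{proof}[Proof of part 2 of Theorem~\ref{th:criterion}]
The convergence of the integral implies $\alpha\ge1$, so (R) holds. By Lemma~\ref{lem:symbol}, for large $\xi$,
\begin{equation}\label{eq:dyadic}
\frac\xi{\rho(\xi)}\le C\int_\xi^{2\xi}\frac{\mathrm dr}{\rho(r)}\le CI(\xi).
\end{equation}

\step{Step 1: upper bound.} We recall the iteration of~\cite{LR}. For large $N$, set
\[
\xi_j=2^jN,\qquad\tau_j=(3\kappa+5)\,\xi_j/\rho(\xi_j).
\]
By~\eqref{eq:dyadic}, $\sum_j2\tau_j\le C_1I(N)\le1$. If $g=E([0,\xi_j])g$, then~\eqref{eq:spectral} gives
\[
\|e^{-\tau_j\rho(\Lambda)}g\|^2\le\frac{\kappa^2e^{2\kappa\xi_j}}{\tau_j}\int_0^{\tau_j}\|e^{-t\rho(\Lambda)}g\|_{L^2(\omega)}^2\dd t .
\]
Here $1/\tau_j$ is at most polynomial in $\xi_j$. By duality, any state $f_j$ can be steered in time $\tau_j$ into the range of $E((\xi_j,\infty))$, by a control with $\|u_j\|\le e^{(\kappa+1)\xi_j}\|f_j\|$.

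We then apply no control for a time $\tau_j$, and call $f_{j+1}$ the resulting state. We have
\[
\|f_{j+1}\|\le e^{(\kappa+2)\xi_j-\tau_j\rho(\xi_j)}\|f_j\|=e^{-(2\kappa+3)\xi_j}\|f_j\|.
\]
So $f_j\to0$ and $\|u_{j+1}\|\le e^{-\xi_j}\|f_0\|$. The concatenated control steers $f_0$ to $0$ in time at most $C_1I(N)$, and its norm is at most $2e^{(\kappa+1)N}\|f_0\|$. For small $T$ we take $N=\mathcal N(T/C_1)$. Null-controllability in larger times follows.

\step{Step 2: choice of an eigenfunction.} Fix a closed coordinate ball $B\subset M\setminus\overline\omega$. We claim that there is $\gamma>1$ such that, for every large $N$, some normalized eigenfunction $\phi$ satisfies
\begin{equation}\label{eq:eigen}
\Lambda\phi=\lambda\phi,\qquad N/\gamma\le\lambda\le N,\qquad\|\phi\|_{L^2(B)}\ge cN^{-d/2}.
\end{equation}
Let $v=\psi e^{i\nu x_1}$, where $\psi$ is a fixed normalized smooth function supported in $B$ and $\nu$ is large. Then $\langle Av,v\rangle\ge c\nu^2$ and $\|Av\|\le C\nu^2$. By the Paley--Zygmund and Chebyshev inequalities, the spectral measure of $v$ for $\Lambda$ gives a mass bounded from below to an interval $[c'\nu,C'\nu]$. By Weyl's law this interval contains $O(\nu^d)$ eigenvalues, so one of the eigenfunctions satisfies $|\langle v,\phi\rangle|\ge c\nu^{-d/2}$. Taking $\nu=N/C'$ proves the claim.

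\step{Step 3: lower bound.} Let $\chi$ and $O$ be associated with $B$ as above, and let $c_0$ be given by Proposition~\ref{prop:small}. For small $T$, take $N=\mathcal N(2T/c_0)$ and $\phi$ as in~\eqref{eq:eigen}. We steer $f_0=\one_B\phi/\|\phi\|_{L^2(B)}$ to $0$ with $\|u\|\le C_T$, so that $m\le1+C_T$.

We write~\eqref{eq:cut} at the point $\lambda$ and take the scalar product with $\phi$. The left-hand side disappears, and we obtain
\[
e^{-T\rho(\lambda)}\|\phi\|_{L^2(B)}\le C\lambda(1+C_T)\,e^{-c_0\rho(\lambda)I(\lambda)}.
\]
Now $T=c_0I(N)/2\le c_0I(\lambda)/2$, and $\rho(\lambda)I(\lambda)\ge c\lambda$ by~\eqref{eq:dyadic}. Therefore $\log(1+C_T)\ge cN-C\log N$, which gives the lower bound in~\eqref{eq:cost}.
\end{proof}

\section{Moving control regions}\label{sec:moving}
\subsection{Weak dissipation}\label{sec:sweep}
\begin{proof}[Proof of part 1 of Theorem~\ref{th:second}]
If $\overline Q$ misses a vertical segment, then $Q\subset(0,T)\times\omega$ for some $\omega$ that is not dense, and Theorem~\ref{th:criterion} applies.

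Suppose now that $Q$ meets every vertical segment. This property is invariant under $t\mapsto T-t$. By duality, it is therefore enough to prove that
\begin{equation}\label{eq:obs}
\|g(T)\|\le C\|g\|_{L^2(Q)}\qquad\text{for all }g(t)=e^{-t\rho(\Lambda)}g_0 .
\end{equation}
By compactness, there are $\delta>0$, finitely many open sets $B_j$ covering $\overline M$, and open intervals $J_j$, such that $J_j\times B_j'\subset Q$. Here $B_j'$ is the $2\delta$-neighborhood of $B_j$.

Let $k$ be an even bounded continuous function whose Fourier transform is supported in $[-\delta,\delta]$. Finite speed of propagation gives
\begin{equation}\label{eq:local}
\|k(\Lambda)v\|_{L^2(B_j)}\le\|k\|_\infty\|v\|_{L^2(B_j')}.
\end{equation}
For $k$ in the Schwartz class, this follows by writing $k(\Lambda)$ as an integral of $\cos(s\Lambda)$. In general, multiply $k$ by $\psi(\epsilon\,\cdot)$, where $\psi$ is even, $\psi(0)=1$ and $\widehat\psi\in C_c^\infty$, and let $\epsilon\to0$.

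\step{Step 1: the semigroup is almost local.} Let $a=\delta/2$. Let $\varpi(r)=(T+2)\rho(2r)$ for large $r$, and $\varpi(r)=0$ otherwise. By assumption $\int^\infty\varpi(r)r^{-2}\dd r<\infty$, so there is $\zeta$ as in~\eqref{eq:ingham}. For $0\le\tau\le T$, set
\[
p_\tau(r)=e^{-\tau\rho(|r|)},\qquad k_\tau(r)=\int_\R p_\tau(r+s)\,\zeta(s)\,\frac{\sin(as)}{\pi s}\dd s .
\]
The functions $k_\tau$ are even and uniformly bounded, and their Fourier transforms are supported in $[-\delta,\delta]$. We claim that
\begin{equation}\label{eq:approx}
|k_\tau(r)-p_\tau(r)|\le Ce^{-(T+1)\rho(r)}\qquad(r\ge0,\ 0\le\tau\le T).
\end{equation}

Only large $r$ matter. By~\eqref{eq:ingham}, the part $|s|\ge r/2$ of the integral is $O(e^{-(T+1)\rho(r)})$. Since $\alpha\le1$, the function $s\mapsto p_\tau(r+s)$ extends holomorphically to the disc $|s|\le r/2$, where it is bounded by $1$.

We replace the segment $[-r/2,r/2]$ by the lower half-circle and write $\sin(as)=(e^{ias}-e^{-ias})/2i$. We then move the term containing $e^{ias}$ to the upper half-circle. The residue at $s=0$ contributes $p_\tau(r)$. On its half-circle, each of the functions $e^{\pm ias}\zeta(s)$ is $O(e^{-\varpi(r/2)})$. This proves~\eqref{eq:approx}.

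\step{Step 2: observability up to a compact term.} For $t\in J_j$,
\[
g(T)=k_{T-t}(\Lambda)g(t)+\big((p_{T-t}-k_{T-t})e^{(T-t)\rho}\big)(\Lambda)\,g(T).
\]
We take the norm in $L^2(B_j)$ and use~\eqref{eq:local} and~\eqref{eq:approx}. Integrating over $J_j$ and summing over $j$, we get
\begin{equation}\label{eq:weakobs}
\|g(T)\|\le C\|g\|_{L^2(Q)}+C\|e^{-\rho(\Lambda)}g(T)\|.
\end{equation}
Note that the remainder is a compact operator applied to the \emph{final} state.

\step{Step 3: removal of the compact term.} If~\eqref{eq:obs} fails, there are solutions $g_n$ with $\|g_n(T)\|=1$ and $\|g_n\|_{L^2(Q)}\to0$. We may assume that $g_n(T)$ converges weakly to some $h$. By~\eqref{eq:weakobs}, $h\ne0$.

Let $1\le b\le2$. The function $\zeta(br)e^{T\rho(r)}$ is bounded on $[0,\infty)$. So $\zeta(b\Lambda)g_n(t)$ is bounded and converges weakly to
\[
h_b(t)=\big(\zeta(b\,\cdot)\,e^{(T-t)\rho}\big)(\Lambda)\,h,
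\]
which is analytic in $t>0$. By~\eqref{eq:local} applied to $\zeta(b\,\cdot)$, the function $h_b$ vanishes on $J_j\times B_j$. By analyticity it vanishes on $(0,\infty)\times B_j$.

Since the $B_j$ cover $\overline M$, we get $\zeta(b\Lambda)h=h_b(T)=0$. For each eigenvalue $\lambda$ there is $b\in[1,2]$ with $\zeta(b\lambda)\ne0$. Hence $h=0$, a contradiction.
\end{proof}

\subsection{The half-heat equation}\label{sec:half}
\begin{proof}[Proof of part 2 of Theorem~\ref{th:moving}]
Both directions use the identity $(\partial_t+\Lambda)(\partial_t-\Lambda)=\partial_t^2+\Delta$.

\step{Sufficiency.} Let $Z=([0,T]\times\overline M)\setminus Q$. This compact set contains $\{t=0\}$ and $\{t=T\}$, and none of its connected subsets meets both. By Whyburn's separation lemma~\cite[Ch.~I]{Whyburn}, $Z$ is the disjoint union of two compact sets $Z_0\supset\{t=0\}$ and $Z_1\supset\{t=T\}$. Let $\theta$ be smooth, equal to $1$ near $Z_0$ and to $0$ near $Z_1$.

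With $P=E(\{0\})$, set
\[
w(t)=tPf_0-(2\Lambda)^{-1}e^{-t\Lambda}(f_0-Pf_0).
\]
This function is smooth and harmonic for $t>0$, satisfies the boundary condition, and $(\partial_t-\Lambda)w=e^{-t\Lambda}f_0$. So $f=(\partial_t-\Lambda)(\theta w)$ equals $e^{-t\Lambda}f_0$ for small $t$ and vanishes for $t$ near $T$. Finally,
\[
(\partial_t+\Lambda)f=[\partial_t^2+\Delta,\theta]\,w
\]
is smooth and compactly supported in $Q$. It is the required control.

\step{Necessity.} Suppose that $\overline Q$ misses a crossing, and let $\mathcal U$ be the component of $([0,T]\times\overline M)\setminus\overline Q$ that contains it. The set $\mathcal U$ is relatively open, so its intersection $\mathcal U^\circ$ with $(0,T)\times M$ is connected. Moreover, $\mathcal U$ contains $[0,\epsilon)\times B_0$ and $(T-\epsilon,T]\times B_1$ for some $\epsilon>0$ and some open balls $B_0,B_1\subset M$.

Let $f$ be a solution with $f(T)=0$. We extend $f$ and $u$ by $0$ for $t>T$, and set
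\[
w(t)=-\int_t^\infty e^{-(s-t)\Lambda}f(s)\dd s .
\]
Then $w\in C([0,\infty);L^2)$, and for $h\in D(\Lambda)$,
\begin{equation}\label{eq:w}
\partial_t\langle w,h\rangle=\langle f,h\rangle+\langle w,\Lambda h\rangle .
\end{equation}
Differentiating once more gives $(\partial_t^2+\Delta)w=\one_Qu$ in the sense of distributions on $(0,\infty)\times M$. So $w$ is harmonic on the connected open set $\mathcal U^\circ\cup((T-\epsilon,\infty)\times B_1)$. It vanishes for $t>T$, hence also on $[0,\epsilon)\times B_0$.

By~\eqref{eq:w}, it follows that $\langle f_0,h\rangle=-\langle w(0),\Lambda h\rangle$ for $h\in C_c^\infty(B_0)$. Let $B\Subset B_0$ be a smaller ball. Since $\Lambda h=(2\sqrt\pi)^{-1}\int_0^\infty(h-e^{-sA}h)s^{-3/2}\dd s$, we find
\[
\one_Bf_0=Sw(0),\qquad S=\frac1{2\sqrt\pi}\int_0^\infty\one_B\,e^{-sA}\,\one_{M\setminus B_0}\,\frac{\mathrm ds}{s^{3/2}} .
\]
The operators $\one_Be^{-sA}\one_{M\setminus B_0}$ are compact. Their norm is $O(e^{-c/s})$, by finite speed of propagation and the formula $e^{-sA}=(4\pi s)^{-1/2}\int_\R e^{-\tau^2/4s}\cos(\tau\Lambda)\dd\tau$. So $S$ is compact, and its range cannot contain $L^2(B)$. Hence some $f_0$ cannot be steered to $0$.
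\end{proof}

\subsection{The case where both integrals diverge}
Here we show that a control which starts after a delay, however short, cannot remove the high frequencies of any state.

\begin{proposition}\label{prop:wait}
Let $M$ be arbitrary, and let $\rho$ be a regular symbol with
\[
\int^\infty\frac{\mathrm d\xi}{\rho(\xi)}=\int^\infty\frac{\rho(\xi)}{\xi^2}\dd\xi=\infty .
\]
Let $Q=(T_1,T)\times\omega$, where $0<T_1<T$ and $\omega$ is not dense. If $f(T)$ is low-frequency, then so is $f_0$.
\end{proposition}

\begin{proof}
The order of $\rho$ is necessarily $1$, so (R) holds. Let $F$ be as in Lemma~\ref{lem:F}, and fix $h\in C_c^\infty(M\setminus\overline\omega)$. For $\xi\in\Cc\setminus\R$ we write
\[
\Phi(\xi)=\langle F(\xi),h\rangle=e^{-T\rho(\xi)}G(\xi)+V(\xi),
\]
where
\[
G(\xi)=\langle(A-\xi^2)^{-1}f_0,h\rangle,\qquad
V(\xi)=\int_{T_1}^Te^{-(T-t)\rho(\xi)}\langle(A-\xi^2)^{-1}\one_\omega u(t),h\rangle\dd t .
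\]
The resolvent has norm at most $1$ for $\lvert\Im\xi\rvert\ge1$, so $G$ is bounded there.

\step{Step 1: use of the first integral.} We show that
\begin{equation}\label{eq:shift}
|\Phi(\sigma(z))|\le C|z|^2e^{-T\Re z}\qquad(\Re z\ge K_1+1).
\end{equation}
Consider the inverse Laplace transform
\[
W(\tau)=\frac1{2\pi i}\int_{\Re z=K_1}e^{\tau z}\,\Phi(\sigma(z))\,\frac{\mathrm dz}{z^2}.
\]
Since $\Phi\circ\sigma$ is bounded, $W$ vanishes for $\tau\le0$ and $|W(\tau)|\le Ce^{K_1\tau}$. Also $z^{-2}\Phi(\sigma(z))=\int_0^\infty e^{-\tau z}W(\tau)\dd\tau$ for $\Re z>K_1$. So~\eqref{eq:shift} will follow if we prove that $W=0$ on $(-\infty,T)$.

We split $W$ into three terms. The part $\lvert\Im z\rvert\le K_1$ of the integral is entire in $\tau$.

On the two remaining half-lines, consider the contribution of $e^{-Tz}G(\sigma(z))$. For $\tau<T$ we can rotate the half-lines to $K_1\pm iK_1+e^{\pm i\pi/4}\R_+$, since $G\circ\sigma$ is holomorphic and bounded in between by~\eqref{eq:imsigma}. This contribution is therefore real analytic on $(-\infty,T)$.

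For the last term, Lemma~\ref{lem:resolvent} gives $|V(\sigma(K_1+iy))|\le Ce^{-c\sigma(|y|)}$ for $|y|\ge K_1$, and we may assume $c\le1$.

Set
\[
\tilde\sigma(y)=\min(\sigma(y),y),\qquad M_k=\sup_{y\ge K_1}y^ke^{-c\tilde\sigma(y)}.
\]
Then $k!\le C^{k+1}M_k$. So $W$ is smooth on $(-\infty,T)$, and $|W^{(k)}|\le C^{k+1}M_k$ on each compact subinterval.

It remains to check the Denjoy--Carleman condition. For large $y$, the function $\tilde\sigma(y)/\sqrt y$ is increasing and $\tilde\sigma(2y)\le4\tilde\sigma(y)$. Let $r$ be large and $k=\lfloor c\tilde\sigma(r)/4\rfloor$. For $y\ge r/2$,
\[
k\log(2y/r)\le c\,\tilde\sigma(r/2)\sqrt{2y/r}\le c\,\tilde\sigma(y).
\]
Hence $M_k\le(r/2)^k$, and $\log(r^k/M_k)\ge c'\tilde\sigma(r)$.

Finally, $\int^\infty\tilde\sigma(r)r^{-2}\dd r=\infty$. If $\sigma(r)\le r$ for all large $r$, this is~\eqref{eq:fubini}. Otherwise there are arbitrarily large $r$ with $\sigma(r)>r$, and for each of them the integral over $[r,2r]$ is at least $1/2$. So the Denjoy--Carleman theorem applies, and~\eqref{eq:shift} is proved.

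\step{Step 2: use of the second integral.} On the half-plane $\{\Im\xi\ge K_2\}$, with $K_2$ large, let
\[
\Psi(\xi)=\xi^{-3}e^{(T-T_1)\rho(\xi)}V(\xi).
\]
Where $\Re\rho(\xi)\le K_1+1$, the definition of $V$ shows that $\Psi$ is bounded.

Where $\Re\rho(\xi)\ge K_1+1$, we have $\xi=\sigma(\rho(\xi))$ by Lemma~\ref{lem:symbol}. We write $V=\Phi-e^{-T\rho}G$ and use~\eqref{eq:shift} together with $|\rho(\xi)|^2\le C|\xi|^3$. This gives $|\Psi(\xi)|\le Ce^{-T_1\Re\rho(\xi)}$.

So $\Psi$ is bounded on the half-plane, and $|\Psi(x+iK_2)|\le Ce^{-T_1\rho(x)/2}$ for large $x>0$. Since $\int^\infty\rho(x)x^{-2}\dd x=\infty$, Poisson's inequality gives $\Psi=0$. The same argument applies in the lower half-plane. By analytic continuation, $V=0$ on $\Cc\setminus\R$.

\step{Step 3: conclusion.} We now know that $G=e^{T\rho}\Phi$ extends holomorphically across $(K,\infty)$. By the Stieltjes inversion formula, the measure $\langle E(\cdot)f_0,h\rangle$ vanishes on $(K,\infty)$. This holds for every $h\in C_c^\infty(M\setminus\overline\omega)$.

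So the harmonic function $e^{-s\Lambda}E((K,\infty))f_0$ vanishes on $(0,\infty)\times(M\setminus\overline\omega)$. By unique continuation, $E((K,\infty))f_0=0$.
\end{proof}

\subsection{End of the proofs}
\begin{proof}[Proof of part 2 of Theorem~\ref{th:second}]
We may assume that $a_1<b_1<a_2<\dots<b_n$ and that the $\omega_j$ are closed and nonempty. If $f(T)=0$, then $f(b_n)=0$, because the semigroup is injective.

We apply Proposition~\ref{prop:wait} on $[b_{j-1},b_j]$ for $j=n,n-1,\dots,2$. It shows that $f(b_1)$ is low-frequency. By Proposition~\ref{prop:lack}, this is impossible if $f_0\neq0$ is compactly supported in $M\setminus\omega_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:moving} and Corollary~\ref{cor:drift}]
Part~1 of Theorem~\ref{th:moving} is a special case of part~1 of Theorem~\ref{th:second}. Part~2 was proved in Section~\ref{sec:half}. Part~3 follows from Theorem~\ref{th:criterion}, since $Q$ contains a small cylinder.

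For the corollary, the function $f(t,x+tc)$ solves~\eqref{eq:main} with $Q=\{(t,x):x+tc\in\omega\}$. By assumption, this set meets every vertical segment. On the other hand, if $x_0\notin\overline\omega$, the crossing $\{(t,x_0-tc):0\le t\le T\}$ misses $\overline Q$, whatever $T$ is.
\end{proof}

\appendix
\section{Other equations}\label{sec:other}
In this appendix, $M$ is arbitrary and $\omega$ is not dense.

\subsection{Complex symbols}
Adding a constant to $\rho$ does not affect null-controllability. Up to this normalization, (W) is the hypothesis made in~\cite{Koenig20} on the generalized fractional heat equation. So Proposition~\ref{prop:lack} extends the result obtained there to every manifold and every domain.

This includes the fractional Schr\"odinger equation, $\rho(\xi)=i\xi^\alpha$ with $0\le\alpha<1$. On compact manifolds that equation was studied by Maci\`a~\cite{Macia}.

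\subsection{Plates with structural damping}
Consider
\begin{equation}\label{eq:plate}
(\partial_t^2+A^\gamma\partial_t+A^2)y=\one_\omega u .
\end{equation}
On a smooth bounded domain with hinged boundary conditions, Miller~\cite{MillerPlate} obtained null-controllability from any open set for $1/2<\gamma<3/2$. The upper limit is sharp in every geometry.

\begin{corollary}
If $3/2\le\gamma\le2$, equation~\eqref{eq:plate} is not null-controllable on $\omega$ in any time.
\end{corollary}

\begin{proof}
Let $\rho_\pm(\xi)$ be the roots of $X^2-\xi^{2\gamma}X+\xi^4$. They have nonnegative real parts, and we label them so that, for large $\xi$,
\[
\rho_-(\xi)=\frac{2\xi^{4-2\gamma}}{1+\sqrt{1-4\xi^{4-4\gamma}}}.
\]
If $\gamma>3/2$, then $\rho_-$ satisfies (W). If $\gamma=3/2$, it satisfies (R) and $\rho_-(\xi)\sim\xi$.

Suppose that $u$ steers $(y,\partial_ty)$ from $(0,f_0)$ to $(0,0)$. Then $f=\partial_ty+\rho_+(\Lambda)y$ solves~\eqref{eq:main} with symbol $\rho_-$, as one checks after applying $E([0,N])$ for each $N$. It satisfies $f(0)=f_0$ and $f(T)=0$. By Proposition~\ref{prop:lack}, this is impossible if $f_0\ne0$ is compactly supported outside $\overline\omega$.
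\end{proof}

\end{document}
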